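# The wavefront upper bound conjecture in depth zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive $p$-adic group that splits over an unramified extension, with $p$ large. We prove the wavefront upper bound conjectured by Ciubotaru–Kim and Hazeltine–Liu–Lo–Shahidi for all irreducible depth-zero representations of $G$. We deduce it for all constituents of principal series of split groups, and obtain a bound on Fourier coefficients of automorphic forms on any reductive group.

## 1. Introduction

Let $k$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$. Let $G$ be a connected reductive $k$-group that splits over an unramified extension. We assume that $p$ is large, as in [Ok, CMO2], and prime to the order of the Weyl group $W$.

For an irreducible representation $\pi$, write $\mathrm{WF}(\pi)$ for its geometric wavefront set and $\hat\pi$ for its Aubert–Zelevinsky dual. Write $N_\pi\subset\mathfrak g^\vee$ for its *monodromy*, the nilpotent orbit of its Langlands parameter. Let $d$ be Spaltenstein–Barbasch–Vogan duality.

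**Conjecture** [CK, Conj. 1.1; HLLS, Conj. 1.1]. Every $O\in \mathrm{WF}(\hat\pi)$ satisfies $O\le d(N_\pi)$.

### Previous results

The conjecture is known in the following cases:

- $GL_n$ [MW], and unipotent representations of $SO_{2n+1}$ [Wa].
- Unipotent representations of inner forms of split groups that have real infinitesimal character [CMO1, CMO2] or are supercuspidal [CMO3].
- $G_2$, and depth-zero supercuspidals of classical groups [CK].
- Generic $\hat\pi$, assuming properties of the Langlands correspondence [Lo].

For split symplectic and orthogonal groups and large $p$, Atobe–Ciubotaru [AC] prove the inequality of dimensions, and the conjecture itself under a hypothesis on twisted transfer. Lo [Lo] cites the conjecture as established by them for $Sp_{2n}$ and $SO_{2n+1}$. For general $G$, the supercuspidal and unipotent cases of depth zero were both open.

### The monodromy

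The following standard rules determine $N_\pi$ in depth zero. Here $h(N)$ is the Dynkin element of $N$.

- **(N1)** The monodromy of a Langlands quotient is the saturation of that of its tempered datum.
- **(N2)** If $\pi$ is tempered, with supercuspidal support $\pi_M$ of real central exponent $e$, then $h(N_\pi)/2$ is conjugate to $\nu(\pi):=h(N_{\pi_M})/2+e$.
- **(N3)** The monodromy of a depth-zero supercuspidal is the saturation of that of the unipotent supercuspidal attached to it by Jordan decomposition (see §5).

Rule (N2) holds whenever tempered representations have bounded parameters and infinitesimal parameters respect supercuspidal support. Rule (N3) is how parameters are constructed in [Mi]. The correspondence for unipotent representations [L5, Sol] satisfies all three rules.

We take these rules as the definition of $N_\pi$, and we prove that the orbit required by (N2) exists. Thus we do not assume a full Langlands correspondence, and our results apply to any correspondence obeying the rules.

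### Results

**Theorem 1.** *The conjecture holds for every irreducible depth-zero representation of $G(k)$.*

**Corollary 2.** *If $G$ is split, the conjecture holds for every irreducible subquotient of a principal series, of any depth.*

In Corollary 2, characters of tori have monodromy $0$, and (N1) and (N2) define $N_\pi$.

**Corollary 3.** *Let $\Pi$ be an irreducible space of automorphic forms on a connected reductive group over a number field. Let $v$ be a place of large residue characteristic at which the group splits. Suppose $\Pi_v$ is spherical with Satake parameter $tq^{h/2}$, where $(e,h,f)$ is an $\mathfrak{sl}_2$-triple for an orbit $N$ and $t$ centralizes the triple. Then every nilpotent orbit supporting a nonzero Fourier coefficient of $\Pi$ is $\le d(N)$.*

This is the upper bound in Jiang's global conjecture, treated for classical groups in [JL].

We do not treat ramified groups or general representations of positive depth. Nor do we prove that the bound is attained in every tempered packet.

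### Method

The key idea comes from Ciubotaru–Mason-Brown–Okada [CMO2]. They read the wavefront set from parahoric restrictions, compute these at $q=1$, and bound them using the triangularity of generalized Springer representations.

In §3 we obtain such a bound for every infinitesimal character. In §4 we use unipotent representations with non-real infinitesimal character to control non-unipotent ones: a generator of tame inertia is treated as the Frobenius eigenvalue of an auxiliary Iwahori-spherical representation.

## 2. Preliminaries

### 2.1. Orbits and Weyl groups

Let $X$ be the cocharacter lattice and $\Phi$ the absolute root system. Identify an apartment over the maximal unramified extension with $X\otimes\mathbb R$. A point $x$ gives a subsystem $\Phi_x=\{\alpha:\alpha(x)\in\mathbb Z\}$ with Weyl group $W_x$. We write $L_x$ both for the reductive quotient at $x$ and for the complex pseudo-Levi subgroup with roots $\Phi_x$. Geometric orbits are identified with complex ones. We write Sat and Ind for saturation and induction of orbits. For Levi subgroups, $d\circ\mathrm{Sat}=\mathrm{Ind}\circ d$.

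For an irreducible Weyl group representation $E$, let $O(E)$ and $O^\vee(E)$ be its Springer supports for the group and its dual. In both the ordinary and generalized correspondences, the trivial representation has the largest support. Let $E^{sp}$ be the special member of the family of $E$, and put $E^*=(E\otimes\mathrm{sgn})^{sp}$. Then $d(O(E^{sp}))=O^\vee(E^*)$.

For an orbit $O$ of $L_x$, let $E$ be the special representation of $W_x$ with $O^\vee(E)=d(O)$. The Sommers dual [Som] is
$$\delta(x,O)=O^\vee(j_{W_x}^WE).$$
Its dimension is $|\Phi|-2b(O)$, where $b(O)=(|\Phi_x|-\dim d(O))/2$. We use these known facts.

- **(D1)** $\delta(x,O)\le d(\mathrm{Sat}\,O)$, with equality if $L_x$ is a Levi subgroup [Ac, Som]. Hence $N\le\delta(x,O)$ implies $\mathrm{Sat}\,O\le d(N)$.
- **(D2)** $\delta(x,\cdot)$ reverses order. Indeed, $j$-induction describes the passage from finite to affine two-sided cells [L3], and the orders on cells are closure orders [Ge, Be].
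- **(D3)** If $L_y$ is a Levi subgroup of $L_x$, then $\delta(y,O)=\delta(x,\mathrm{Sat}\,O)$. If $L_y$ lies in a Levi subgroup $M$ of $G$, then $\delta(y,O)=\mathrm{Ind}\,\delta_M(y,O)$. Both follow from transitivity of $j$-induction.
- **(D4)** If $E\in\mathrm{Irr}\,W$ and $E'$ occurs in $E|_{W_x}$, then $O^\vee(E)\le\delta(x,O(E'^*))$. This is condition (iii) of faithfulness [CMO2, §5.8] for the ordinary Springer correspondence.
- **(D5)** In any generalized Springer series, if $E_1$ occurs in the restriction of $E$ to a parabolic subgroup, then $\mathrm{Sat}\,O(E_1)\le O(E)\le\mathrm{Ind}\,O(E_1)$ [L2, §8].

### 2.2. K-types

A *K-type* of $\pi$ is a pair $(x,\tau)$, where $\tau$ is an irreducible $L_x(\mathbb F_q)$-constituent of $\pi^{G_{x,0+}}$. Write $R$ and ${}^*R$ for Harish-Chandra induction and restriction, and $D$ for Alvis–Curtis duality. By [MP] and the Mackey formula:

- **(P1)** If $x$ lies in the building of $M$, then $(r_P\pi)^{M_{x,0+}}={}^*R(\pi^{G_{x,0+}})$.
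- **(P2)** $(i_P\sigma)^{G_{x,0+}}$ is a sum, over $P\backslash G/G_{x,0}$, of representations Harish-Chandra induced from parahoric restrictions of conjugates of $\sigma$.

Each $\tau$ has a unipotent support $O_\tau$ [L4, AA]. The character $\tau$ is nonzero somewhere on $O_\tau$, and vanishes on unipotent classes outside its closure. The class $O_\tau$ is also the Kawanaka wavefront set of $D\tau$.

Suppose $\tau$ lies in the Lusztig series of $s$, and $W'$ is the Weyl group of the connected centralizer of $s$. If $E\in\mathrm{Irr}\,W'$ is the special representation for the family of the Jordan correspondent of $\tau$, then
$$O_\tau=O(j_{W'}^{W_x}E).\tag{2.1}$$
Also,
$$\tau\subset R\tau_1\implies O_\tau\le\mathrm{Ind}\,O_{\tau_1}.\tag{2.2}$$
To see this, choose $u\in O_\tau$ whose generalized Gelfand–Graev character $\Gamma_u$ contains $\pm D\tau$. Then $\langle R\tau_1,D\Gamma_u\rangle\ne0$. But $D\Gamma_u$ is supported on unipotent classes $\ge O_\tau$ [L4], while $R\tau_1$ vanishes on unipotent classes outside the closure of $\mathrm{Ind}\,O_{\tau_1}$.

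**Lemma 2.1.** *If $\pi$ has depth zero, $\mathrm{WF}(\hat\pi)$ consists of the maximal orbits among the $\mathrm{Sat}\,O_\tau$, for $(x,\tau)$ a K-type of $\pi$.*

*Proof.* By [BM; Ok, Thm. 1.18], the wavefront set consists of the maximal saturations of Kawanaka wavefront sets of K-types. So it suffices to show that $\hat\pi^{G_{x,0+}}=\pm D(\pi^{G_{x,0+}})$.

Apply (P1) and (P2) to $\hat\pi=\pm\sum_P(-1)^{\dim A_P}i_Pr_P\pi$. The resulting terms are indexed by the cones $c$ of the relative Weyl fan of $G$ inside a closed Weyl chamber of $L_x$. The term for $c$ is $(-1)^{\dim c}R_f{}^*R_f(\pi^{G_{x,0+}})$, where $f$ is the open face of that chamber containing $c$. Since $\sum_{c\subset f}(-1)^{\dim c}=(-1)^{\dim f}$, the sum is $\pm D(\pi^{G_{x,0+}})$. ∎

### 2.3. Unipotent representations

An irreducible unipotent $\pi$ gives a module over an affine Hecke algebra with Bernstein lattice $\Lambda$. For a unitary character $t$ of $\Lambda$, let $\pi[t]$ be the sum of the generalized weight spaces with unitary part $t$.

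The classification [L5, Sol] attaches to $t$ a compact semisimple element of $G^\vee\rtimes\mathrm{Frob}$, with connected centralizer $Z_t$. It also attaches a cuspidal datum for $Z_t$, with relative Weyl group $W_t$. The space $\pi[t]$ is a module over the corresponding graded Hecke algebra, hence over $W_t$. **We always twist this $W_t$-action by the sign character.** Let $N(t,E)\subset\mathfrak g^\vee$ be the saturation of the generalized Springer support of $E\in\mathrm{Irr}\,W_t$.

- **(H1)** Every constituent $E$ of a nonzero $\pi[t]$ satisfies $N(t,E)\ge N_\pi$, with equality for at least one. Every pair $(t,E)$ occurs with equality for some tempered $\pi$.
- **(H2)** Let $G$ be adjoint, $\pi$ tempered and $\pi[t]\ne0$. Let $\Lambda\rtimes W_0$ be the affine Weyl group of the Hecke algebra. The Alvis–Curtis duals of the K-types at $x$ in the given Harish-Chandra series are labelled by the constituents of
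$$\mathrm{Ind}_{\Lambda\rtimes W_t}^{\Lambda\rtimes W_0}(t\otimes\pi[t])$$
restricted to the reflection subgroup fixing $x$.
- **(H3)** Bernstein components of Jacquet modules are obtained by restriction to parabolic subalgebras [BK].

Facts (H1) and (H2) are the triangularity and deformation results of [CMO2, §§3.5–3.7, 4.4]. They concern only the Hecke algebras, so by [L5, II] they also apply to outer forms.

## 3. K-types bound the monodromy

**Theorem 3.1.** *If $\pi$ is irreducible and unipotent and $(x,\tau)$ is a K-type of $\pi$, then $N_\pi\le\mu:=\delta(x,O_\tau)$.*

For real infinitesimal character and inner forms of split groups, this is in [CMO2]. For Iwahori-spherical representations of split groups it can also be extracted from [L3, Be].

We induct on the semisimple rank. Both sides are compatible with passage to the adjoint group, products and unramified restriction of scalars [Sol]. So assume $G$ is adjoint and absolutely simple.

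### Step 1. Reduction to discrete series

If $\pi$ is not square-integrable, it is a subquotient of some $i_P\sigma$ with $M\neq G$ and $N_\pi=\mathrm{Sat}\,N_\sigma$. By (P2), we may assume $\tau\subset R\tau_1$ for a K-type $(x,\tau_1)$ of $\sigma$. Put $O=O_{\tau_1}$, a special orbit. By induction, (2.2) and (D2), it suffices to prove
$$\mathrm{Sat}\,\delta_M(x,O)\le\delta(x,\mathrm{Ind}\,O).$$

Let $E_1\in\mathrm{Irr}(W_x\cap W_M)$ be special with $O^\vee(E_1)=d(O)$. Then $E_1\otimes\mathrm{sgn}$ lies in the family of $O$. Truncated induction of families [L1, Ch. 4] gives a constituent $E'$ of $\mathrm{Ind}^{W_x}E_1$ with $O(E'^*)=\mathrm{Ind}\,O$. By Mackey's formula, $E'$ occurs in $E|_{W_x}$ for some constituent $E$ of $\mathrm{Ind}_{W_M}^W(j^{W_M}E_1)$. Now (D5) and (D4) give
$$\mathrm{Sat}\,\delta_M(x,O)\le O^\vee(E)\le\delta(x,\mathrm{Ind}\,O).$$

### Step 2. Reduction by Jacquet modules

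Suppose $x$ is not a vertex. Then $L_x$ is also the reductive quotient at $x$ of a proper Levi subgroup $M$. By (P1), $(x,\tau)$ is a K-type of an irreducible subquotient $\sigma$ of $r_P\pi$.

By (H1), some $\sigma[t]$ has a constituent $E_1$ with saturated support $N_\sigma$. By (H3), $E_1$ occurs in the restriction of a constituent $E$ of $\pi[t]$. Then (H1), (D5), induction and (D3) give
$$N_\pi\le N(t,E)\le\mathrm{Ind}\,N_\sigma\le\mathrm{Ind}\,\delta_M(x,O_\tau)=\mu .$$

Now let $x$ be a vertex, and choose a rational $u\in O_\tau$ with $\tau(u)\ne0$. Suppose $u$ lies in the Levi factor $L_y$ of a proper rational parabolic subgroup $L_yU$ of $L_x$. We claim ${}^*R\tau(u)\neq0$.

A central cocharacter of $L_y$ contracts $uU$ to $u$. So every class meeting $uU$ is $\ge O_\tau$, and $\tau$ vanishes on $uU\setminus O_\tau$. The set $uU\cap O_\tau$ is the attracting set of $u$ in the smooth variety $O_\tau$. It is therefore smooth and irreducible, with the same tangent space at $u$ as the closed $U$-conjugacy class of $u$. So it equals that class. The stabilizer $Z_U(u)$ is connected, again by contraction, so the rational points form one $U(\mathbb F_q)$-class. Thus ${}^*R\tau(u)$ is a positive multiple of $\tau(u)$.

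Hence some K-type $(y,\tau_1)$ has $\mathrm{Sat}\,O_{\tau_1}\ge O_\tau$. Since $y$ is not a vertex, $N_\pi\le\delta(y,O_{\tau_1})\le\mu$ by (D2) and (D3).

We may therefore assume that **$\pi$ is square-integrable, $x$ is a vertex, and $u$ lies in no proper split Levi subgroup**. In particular, if $\pi[t]\ne0$, then $Z_t$ is semisimple and $N_\pi$ comes from a distinguished orbit of $Z_t$.

### Step 3. Classical types

For inner forms of $PGL_n$, $\pi$ is a twist of the Steinberg representation. Then $O_\tau=0$ and $\mu$ is regular.

The other classical groups are treated together. The use of Littlewood–Richardson estimates follows [Wa, CMO2]. The tables of [L5] attach to the type an integer $n\geq 0$ and numbers $m_+\ge m_-\ge0$ (compare [Op]). Put
$$m_0=m_++m_-,\qquad m_1=m_+-m_-.$$
Put $\kappa=4$ for the quaternionic forms and $\kappa=2$ otherwise. The tables give the following description.

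**(a)** The affine reflection group is $D_\infty\wr S_n$, where $D_\infty=\langle r_0,r_1\rangle$. If $m_1=0$, or $m_0=m_1=0$, it is instead the usual subgroup of type $\tilde B_n$, respectively $\tilde D_n$.

**(b)** The reflection subgroup fixing $x$ lies in $(\langle r_0\rangle\wr S_{n_0})\times(\langle r_1\rangle\wr S_{n_1})$. Correspondingly, $L_x$ has two classical factors, indexed by $a=0,1$.

- If $m_a\in\mathbb Z$, factor $a$ is symplectic or orthogonal, and its series consists of symbols of defect $m_a$.
- Otherwise factor $a$ is unitary, and its series has 2-core $(m_a-\frac12,\dots,1)$.

The quaternionic forms are those with one factor of each kind. Their symplectic or orthogonal factor is over $\mathbb F_{q^2}$.

**(c)** We may take $t=(1^{n_+},(-1)^{n_-})$. The group $Z_t$ has two classical factors. Their cuspidal data have partitions given by the positive terms of $\kappa(m_\pm-\frac12,m_\pm-\frac32,\dots)$. When $\kappa=4$ these are genuine cuspidal data for spin groups.

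For a partition $\lambda$, put $S_r(\lambda)=\lambda_1+\dots+\lambda_r$. Call $r$ a *break* if $r=0$ or $\lambda_r>\lambda_{r+1}$. Define
$$B_r(\alpha,\beta;m)=\max_{i+j=r}\Big[S_i(\alpha)+S_j(\beta)+\tfrac12(i-j)(2m-i+j)\Big].$$
Define $A_r(\alpha,\beta;m)$ by the same formula with $\frac14$ in place of $\frac12$.

*Springer symbols.* Suppose $(\alpha,\beta)$ has generalized Springer support $\lambda$ in the series with parameters $\kappa,m$. After a shift, the entries of its symbol are the numbers $\alpha_i-2i+m$ and $\beta_j-2j-m$. In decreasing order, these are the numbers $\lambda_l/\kappa-l-\frac12$, except that certain disjoint adjacent pairs with $\lambda_l=\lambda_{l+1}$ are moved closer together, keeping their sum.

For $\kappa=2$ this is the description in [L2, §§11–13]. For $\kappa=4$ it is the explicit symbol of [CMO2, §5.4], with its rows shifted by $\mp\frac14$ and $m=|\text{defect}-\frac14|$. Summing the $r$ largest entries gives
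$$S_r(\lambda)\ge\kappa B_r(\alpha,\beta;m),\quad\text{with equality at breaks.}\tag{3.1}$$

*Restriction.* Let $(\xi_a,\eta_a)$, for $a=0,1$, be the bipartitions labelling $D\tau$. By (H2), they occur in the restriction of an irreducible representation of $D_\infty\wr S_n$ given by partitions $\alpha_+,\beta_+,\alpha_-,\beta_-$. These are attached, in that order, to the characters
$$(r_0,r_1)\mapsto(1,1),\ (-1,-1),\ (1,-1),\ (-1,1).$$
The pairs $(\alpha_\pm,\beta_\pm)$ label a constituent of $\pi[t]$. For a Weyl group of type $D$, we choose a suitable representation of type $B$ above the given one.

Let $\lambda_\pm$ be the supports of $(\alpha_\pm,\beta_\pm)$. By (H1), $N_\pi\le\lambda:=\lambda_+\cup\lambda_-$.

By Mackey's formula, each $\gamma\in\{\alpha_\pm,\beta_\pm\}$ occurs in a Littlewood–Richardson product $\gamma^0\cdot\gamma^1$, in such a way that
$$\xi_0\subset\alpha_+^0\cdot\alpha_-^0,\quad \eta_0\subset\beta_+^0\cdot\beta_-^0,\quad \xi_1\subset\alpha_+^1\cdot\beta_-^1,\quad \eta_1\subset\beta_+^1\cdot\alpha_-^1 .$$
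Every constituent of $\gamma'\cdot\gamma''$ lies between $\gamma'\cup\gamma''$ and $\gamma'+\gamma''$ in dominance order. Hence
$$\begin{aligned}&S_i(\alpha_+)+S_j(\beta_+)+S_{i'}(\alpha_-)+S_{j'}(\beta_-)\\&\qquad\le S_{i+i'}(\xi_0)+S_{j+j'}(\eta_0)+S_{i+j'}(\xi_1)+S_{j+i'}(\eta_1).\end{aligned}$$
With $v=i-j$ and $w=i'-j'$, we also have the identity
$$\frac{v(2m_+-v)}2+\frac{w(2m_--w)}2=\frac{(v+w)(2m_0-v-w)}4+\frac{(v-w)(2m_1-v+w)}4 .$$
A break $r$ of $\lambda$ is a sum of breaks $r_\pm$ of $\lambda_\pm$ with $S_r(\lambda)=S_{r_+}(\lambda_+)+S_{r_-}(\lambda_-)$. Adding the last two displays and using (3.1), we obtain at every break
$$S_r(\lambda)\le\kappa(A_r^0+A_r^1),\qquad A_r^a:=A_r(\xi_a,\eta_a;m_a).\tag{3.2}$$

*The orbit $\mu$.* The sum of the $r$ largest numbers among the $\xi_i-i+m/2$ and $\eta_j-j-m/2$ is $A_r(\xi,\eta;m)-r^2/4-r/2$.

If $m\notin\mathbb Z$, the doubles of these numbers are the $\zeta_l-l-\frac12$, where $\zeta$ is the partition labelling the unitary group character. So $2A_r=S_r(\zeta)$.

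If $m\in\mathbb Z$, these numbers are the shifted entries of the Lusztig symbol, so $A_r$ depends only on the family. Let $(\xi',\eta')$ be its special bipartition, of defect $\epsilon\in\{0,1\}$. Its rows interlace, so with $v=r\bmod2$,
$$A_r=S_{\lceil r/2\rceil}(\xi')+S_{\lfloor r/2\rfloor}(\eta')+v(2\epsilon-v)/4 .$$

The orbit $\mu$ is the Springer support of the $j$-induction of the special representation for $D\tau$. Recall that $j$-induction from a product adds partitions in type $A$ and adds bipartitions in types $B,C,D$. From $S_l$ to $W(B_l)$, it sends $\zeta$ to $(\zeta_{\rm odd},\zeta_{\rm even})$, the parts of odd and even index. There are three cases.

- With two unitary factors, $\mu=\zeta^0+\zeta^1$.
- With two symplectic or orthogonal factors, $\mu$ supports $(\xi_0'+\xi_1',\eta_0'+\eta_1')$ in the ordinary Springer correspondence, which has $m=(\epsilon_0+\epsilon_1)/2$.
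- In the quaternionic case, $\mu$ supports $(2\xi'+\zeta_{\rm odd},2\eta'+\zeta_{\rm even})$ in the ordinary Springer correspondence, which has $m=\epsilon$.

In the last two cases, apply (3.1) to the ordinary correspondence, where the constant is $2$, and take $(i,j)=(\lceil r/2\rceil,\lfloor r/2\rfloor)$. In all three cases the result is
$$S_r(\mu)\ge\kappa(A_r^0+A_r^1).$$

With (3.2), this gives $S_r(\lambda)\le S_r(\mu)$ at every break of $\lambda$. It then holds for all $r$, since $S_r(\lambda)$ is linear between breaks and $S_r(\mu)$ is concave. So $N_\pi\le\mu$ as partitions. In type $D$ all parts of $N_\pi$ are odd, so very even orbits cause no ambiguity.

### Step 4. Exceptional types, including ${}^3D_4$

We first compare dimensions using formal degrees, an idea that goes back to [L3]. Normalize Haar measure so that
$$\mathrm{vol}(G_{x,0})=|L_x(\mathbb F_q)|\,q^{-(\dim G+\dim L_x)/2}.$$
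The Plancherel formula, applied to the idempotent of $\tau$, gives
$$\mathrm{fdeg}(\pi)\le\tau(1)/\mathrm{vol}(G_{x,0}).$$

Replace $k$ by its unramified extensions of degree $\equiv1\pmod 6$, keeping the enhanced parameter fixed. By (H2), the labels of the K-types do not change. The polynomial $\tau(1)$ has degree $|\Phi_x|/2-b(O_\tau)$. So the right side has order $q^{\dim\mu/2}$ as $q\to\infty$.

By [Op, FOS], the left side is a constant times the absolute value of the adjoint $\gamma$-factor at $0$. A summand $\mathrm{Sym}^l$ of $\mathfrak g^\vee$ with Frobenius eigenvalue $z$ contributes
$$q^{l/2}\,|1-zq^{-l/2}|\,/\,|1-zq^{-1-l/2}|.$$
Here $|z|=1$, and $z\ne1$ if $l=0$. So the left side has order $q^{\dim N_\pi/2}$. Therefore
$$\dim N_\pi\le\dim\mu=|\Phi|-2b,\qquad b=b(O_\tau).\tag{3.3}$$

Call an orbit *toral* if its connected reductive centralizer is a torus. The orbit $N_\pi$ is toral, because Frobenius acts on that centralizer with finitely many fixed points. The orbit $O_\tau$ is toral by Step 2, because nontrivial semisimple groups over finite fields are isotropic. More precisely, $O_\tau$ is regular on general linear factors, has distinct parts on unitary factors, and has odd parts of multiplicity at most two on orthogonal factors.

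We finish using the tables of centralizers, closures and duality in [Ca, Ch. 13]. The types of $L_x$ are obtained by deleting one Frobenius orbit from the affine diagram.

**$G_2$, $F_4$, ${}^3D_4$.** A toral orbit lies below every orbit of at least its dimension. So (3.3) suffices.

**$E_6$.** The same holds, except for $N_\pi=D_5(a_1)$ and $\mu=A_5$, where $b=4$. Over all forms, the possible values of $b$ are:

| $L_x$ | $E_6$ | $D_5$ | $A_5+A_1$ | $3A_2$ | $A_3+2A_1$ | $D_4$ | $4A_1$ |
|---|---|---|---|---|---|---|---|
| $b$ | $\ge7$ | $\ge7$ | $\ge5$ | $9$ | $8$ | $3$ or $\ge7$ | $4$ |

The type $4A_1$ occurs only for inner forms of the split group. For these, $D_5(a_1)$ carries no discrete parameter, since its reductive centralizer in the adjoint group is a connected one-dimensional torus.

**$E_7$.** The toral orbits of dimension at most 116 are $A_4+A_1<E_7(a_5)<E_7(a_4)$, of dimensions 104, 112 and 116. The first lies below every orbit of dimension at least 104. This settles $b\ge8$.

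The types $E_7$, $D_6+A_1$, $A_7$, $A_5+A_2$, $2A_3+A_1$ and $3A_2$ have $b\ge11,10,9,18,13$ and $9$, respectively. The remaining types $E_6$ and $D_4+2A_1$ have $b\le7$ only when $O_\tau$ is $D_4(a_1)$, or is $(3,3,1,1)$ on $D_4$, respectively. Then $\mu$ is $E_7(a_5)$ or $E_7(a_4)$, and (3.3) suffices.

**$E_8$.** The toral orbits of dimension at most 220 form a chain
$$E_8(a_7)<D_5+A_2<D_7(a_2)<E_6(a_1)+A_1<E_8(b_6),$$
with dimensions 208, 214, 216, 218 and 220. So $b\le16$. The complete list of such cases follows, with $O_\tau$ regular on the type $A$ factor.

| $L_x$ | $O_\tau$ | $b$ | $\mu$ |
|---|---|---|---|
| $E_8$ | $E_8(a_7)$ | 16 | $E_8(a_7)$ |
| $E_7+A_1$ | $A_4+A_1$ | 12 | $d(A_4+2A_1)=D_7(a_2)$ |
| $D_8$ | $(5,5,3,3)$ | 13 | $d(A_4+A_2)=D_5+A_2$ |
| $E_6+A_2$ | $D_4(a_1)$ | 10 | $d(D_4(a_1)+A_2)=E_8(b_6)$ |
| $E_6+A_2$ | $A_4+A_1$ | 14 | $d(A_4+A_2+A_1)=A_6+A_1$ |
| $E_6+A_2$ | $D_5(a_1)$ | 16 | $d(D_5(a_1)+A_2)=E_8(a_7)$ |
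| $D_5+A_3$ | $(5,5)$ | 16 | $d(A_4+A_3)=E_8(a_7)$ |
| $D_5+A_3$ | $(5,3,1,1)$ | 13 | $D_5+A_2$ |

Except in the last row, $O_\tau$ meets a common Levi subgroup of $L_x$ and $G$, so (D1) and (D3) compute $\mu$. In the last row $\mathrm{Sat}\,O_\tau=A_4+2A_1$. Thus $\mu\le D_7(a_2)$ and $\dim\mu=214$, which forces $\mu=D_5+A_2$.

Each $\mu$ either belongs to the chain or is $A_6+A_1$, which has dimension 212 and lies above $E_8(a_7)$. So (3.3) gives $N_\pi\le\mu$. This proves Theorem 3.1. ∎

By (D1) and Lemma 2.1, Theorem 1 now holds for unipotent representations.

## 4. Exchanging inertia and Frobenius

This section concerns only root systems, so we take $G$ split and adjoint. Let $s\in T^\vee=\mathrm{Hom}(X,\mathbb C^\times)$ be unitary. Put $\Phi^s=\{\alpha:s(\alpha^\vee)=1\}$, with Weyl group $W^s$. For $E_s\in\mathrm{Irr}\,W^s$, the support $O^\vee(E_s)$ is taken in the connected centralizer of $s$. Put
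$$V=\mathrm{Ind}_{X\rtimes W^s}^{X\rtimes W}(s\otimes E_s).$$
For $y\in X\otimes\mathbb R$, embed $W_y$ in $X\rtimes W$ by $w\mapsto(y-wy,w)$.

**Lemma 4.1.**

(a) *If $E\in\mathrm{Irr}\,W_y$ occurs in $V$, then $\mathrm{Sat}\,O(E^*)\le d(\mathrm{Sat}\,O^\vee(E_s))$.*

(b) *In any complex reductive group, if $E'\in\mathrm{Irr}\,W_x$ occurs in $E\in\mathrm{Irr}\,W$, then $\mathrm{Sat}\,O(E')\le O(E^{sp})$.*

*Proof.* By (H1), $E_s$ occurs in $\pi[s]$ for a tempered Iwahori-spherical $\pi$ with monodromy $\mathrm{Sat}\,O^\vee(E_s)$. By (H2) and Theorem 3.1,
$$\mathrm{Sat}\,O^\vee(E_s)\le\delta(y,O(E^*)).$$
Now (D1) gives (a).

For $y=0$ the right side is $O^\vee(E^{sp})$, and $V|_W=\mathrm{Ind}_{W^s}^WE_s$. This gives (b) for $G^\vee$, and hence for every root system. ∎

Fix $x$, and let $W'$ be the Weyl group of $\Phi_x\cap\Phi^s$.

**Theorem 4.2.** *Let $E_x\in\mathrm{Irr}\,W_x$ and $E_s\in\mathrm{Irr}\,W^s$ satisfy $\mathrm{Hom}_{W'}(E_x\otimes\mathrm{sgn},E_s)\ne0$. Then*
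$$\mathrm{Sat}\,O(E_x)\le d(\mathrm{Sat}\,O^\vee(E_s)).$$

*Proof.* Put $W''=W_x\cap W^s$ and $Y=\{y:\Phi_x\subset\Phi_y\}$. Then $Y$ is an additive group. For $y\in Y$, the formula $\chi_y(w)=s(y-wy)$ defines a character of $W''$, and $y\mapsto\chi_y$ is a homomorphism.

We claim that the common kernel of the $\chi_y$ is $W'$. It contains $W'$, since $\chi_y(s_\alpha)=s(\alpha^\vee)^{\alpha(y)}$.

Conversely, let $P\subset Y$ be the coweight lattice of $\Phi_x$. Extend $s|_{\mathbb Z\Phi_x^\vee}$ to a character $\tilde s$ of $P$. This is a semisimple element of the simply connected group with roots $\Phi_x^\vee$. Any $w$ in the common kernel fixes $\tilde s$. By Steinberg's connectedness theorem, $w$ is a product of reflections $s_\alpha$ with $\alpha\in\Phi_x$ and $s(\alpha^\vee)=1$. This proves the claim.

It follows that $W''/W'$ is abelian and that every character of it is some $\chi_y$. This group has an eigenvector in the nonzero space $\mathrm{Hom}_{W'}(E_x\otimes\mathrm{sgn},E_s)$. So for some $y\in Y$,
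$$E_x\otimes\mathrm{sgn}\subset\mathrm{Ind}_{W''}^{W_x}(\chi_y\otimes E_s).$$

By Mackey's formula, the right side occurs in the restriction of $V$ to $W_x\subset W_y$, embedded using $y$. So some constituent $E$ of $V|_{W_y}$ satisfies $E_x\subset(E\otimes\mathrm{sgn})|_{W_x}$. Lemma 4.1(b), applied in $L_y$, gives $L_y\cdot O(E_x)\le O(E^*)$. Lemma 4.1(a) finishes the proof. ∎

**Corollary 4.3.** *For every special $E\in\mathrm{Irr}\,W'$,*
$$\mathrm{Sat}\,O(j_{W'}^{W_x}E)\le d\big(\mathrm{Sat}\,O^\vee(j_{W'}^{W^s}E^*)\big).$$

*Proof.* We may assume $\Phi$ is irreducible. If $\Phi_x=\Phi$, this is (D1) for $G^\vee$. If $E^*=E\otimes\mathrm{sgn}$, it follows from Theorem 4.2.

The equality $E^*=E\otimes\mathrm{sgn}$ fails only for factors of dimension 512 in $E_7$ or 4096 in $E_8$. When $\Phi_x\ne\Phi$, only $E_7$ can occur, and it is then a component of $\Phi_x$. Replace that factor of $j_{W'}^{W_x}E$ by the other 512-dimensional representation, which has the same Springer support $A_4+A_1$. Theorem 4.2 now applies. ∎

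## 5. Proof of Theorem 1

By (N1) and [CK, §2], it suffices to treat tempered $\pi$. Fix a K-type $(x,\rho)$. Choose a K-type $(y,\sigma)$ with $\sigma$ cuspidal, $x$ in the closure of the facet of $y$, and $\rho\subset R\sigma$. Let $M$ be the Levi subgroup attached to $y$, and put $\mathcal A=y+X_*(A_M)\otimes\mathbb R$.

Choose a Deligne–Lusztig pair for $\sigma$. It determines an unramified elliptic maximal torus $T\subset M$ and an element $s\in T^\vee$ of finite order.

Let $H$ be the associated $k$-group with maximal torus $T$ and roots $\Phi^s$, called $G_\theta$ in [Oh]. It shares the apartment of $T$, with its Frobenius action. At $z\in\mathcal A$, its reductive quotient is dual to the connected centralizer of $s$ in the dual of $L_z$.

Jordan decomposition sends $\sigma$ to a cuspidal unipotent representation $\sigma_H$ at $y$. Rule (N3) says that the supercuspidals of $M$ containing $\sigma$ have the saturated monodromy of the supercuspidals of $Z_H(A_M)$ containing $\sigma_H$.

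We recall the structure of the Hecke algebra $\mathcal H$ of $(G_{y,0},\sigma)$ from [Mo].

- It has a basis $T_w$ indexed by a group $\mathcal R\rtimes C$. Each $T_w$ is supported on one double coset.
- The affine reflection group $\mathcal R$ acts on $\mathcal A$. Its walls are those where induction of $\sigma$ has two constituents of different degrees. The ratio of these degrees is the Hecke parameter.
- The $T_w$ with $w\in\mathcal R$ span an Iwahori–Hecke algebra $\mathcal H_{\rm aff}$.
- The group $C$ stabilizes the base alcove. The $T_c$, for $c\in C$, span a twisted group algebra and can be scaled to be unitary.

Jordan decomposition preserves these walls and ratios [Oh]. So $\mathcal H_{\rm aff}$, with its basis, trace and involution, is the Hecke algebra of $\sigma_H$ for the simply connected cover $H_{sc}$ of the derived group of $H$.

Let $V_\pi$ be the $\mathcal H$-module of $\pi$. Choose an irreducible $\mathcal H(\mathcal R_x)$-submodule $\varepsilon$ of $\mathrm{Hom}(R\sigma,\rho)\subset V_\pi$. Since $V_\pi$ is unitary, some irreducible $\mathcal H_{\rm aff}$-summand $V'$ contains a copy of $\varepsilon$.

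Temperedness means weak containment in the regular representation of the Hecke algebra [BHK]. The space $L^2(\mathcal H)$ is a multiple of $L^2(\mathcal H_{\rm aff})$. So $V'$ defines a tempered unipotent representation $\pi_H$ of $H_{sc}(k)$, and $\varepsilon$ labels a K-type $(x,\tau)$ of $\pi_H$. Let $E\in\mathrm{Irr}\,W'$ be the special representation for the family of $\tau$.

**Lemma 5.1.** $O_\rho=O(j_{W'}^{W_x}E)$.

*Proof.* Suppose first that $L_x$ has connected centre. Jordan decomposition can be chosen to commute with Harish-Chandra induction [AM], and it preserves ratios of degrees. It therefore induces a permutation of the labels $\mathrm{Irr}\,\mathcal R_x$ that is compatible with parabolic restriction and is trivial in rank one.

An irreducible Weyl group character is determined by its multiplicities in the parabolic permutation characters, apart from the pairs of degree 2 in $G_2$, 512 in $E_7$ and 4096 in $E_8$ [BC]. Each such pair labels unipotent characters in a single family [Ca, Ch. 13]. So $\tau$ lies in the family of the Jordan correspondent of $\rho$, and (2.1) applies.

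In general, take a regular embedding $L_x\subset\tilde L_x$, and a cuspidal $\tilde\sigma$ above $\sigma$ with Jordan correspondent $\sigma_H$. Inducing $R\sigma$ to $\tilde L_x$ gives a sum of twists of $R\tilde\sigma$ by linear characters. The generators of $\mathcal H(\mathcal R_x)$ act on each summand as the standard generators, because their parameters differ from $1$. So $\varepsilon$ labels a character lying above $\rho$. Neither restriction to $L_x$ nor linear twisting changes the unipotent support. ∎

**Lemma 5.2.** *The element $\nu(\pi)$ is conjugate to $h(N_{\pi_H})/2$. Hence the orbit in (N2) exists, and $N_\pi=\mathrm{Sat}\,N_{\pi_H}$.*

*Proof.* Fix a parabolic subgroup $P$ with Levi factor $M$. For $P$-dominant $\lambda\in X_*(A_M)$, let $\theta_\lambda\in\mathcal H$ be the Bernstein element. It has norm one and is supported on the double coset of $\lambda(\varpi)$. The absolute values of the joint eigenvalues of the $\theta_\lambda$ on $V_\pi$ give the real exponents of the $\sigma$-part of $r_P\pi$ [BK]. The same holds for $\pi_H$.

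Restrict $\lambda$ to a suitable sublattice of finite index. Then $\lambda=\lambda'c$, where $\lambda'\in\mathcal R$ is a dominant translation, and $c\in C$ acts by a translation parallel to all walls of $\mathcal R$. The element $T_c$ commutes with $\mathcal H_{\rm aff}$. Comparing supports and norms gives $\theta_\lambda=\theta_{\lambda'}T_c$, up to a scalar of modulus one.

Choose a joint eigenvalue of the $\theta_{\lambda'}$ on $V'$. Its eigenspace in $V_\pi$ contains a joint eigenvector of the $\theta_\lambda$. Since $T_c$ is unitary, $\theta_\lambda$ and $\theta_{\lambda'}$ have eigenvalues of equal modulus on this vector.

So $\pi$ and $\pi_H$ have supercuspidal supports with the same real exponent. By (N3) these supports have the same Dynkin element. Thus $\nu(\pi)=\nu(\pi_H)$, and (N2) for the unipotent representation $\pi_H$ completes the proof. ∎

Theorem 3.1 for $H_{sc}$ gives $N_{\pi_H}\le O^\vee(j_{W'}^{W^s}E^*)$. By Lemma 5.1, Corollary 4.3 and Lemma 5.2,
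$$\mathrm{Sat}\,O_\rho\le d\big(\mathrm{Sat}\,O^\vee(j_{W'}^{W^s}E^*)\big)\le d(N_\pi).$$
This holds for every K-type of $\pi$, so Lemma 2.1 proves Theorem 1. ∎

## 6. Proofs of the corollaries

*Proof of Corollary 2.* Unitary induction preserves $\nu$. By (N1), (N2) and the induction argument of [CK, §2], we may therefore assume $\pi$ is square-integrable modulo the centre.

Let $\chi$ be the inducing character. Its restriction to $T_{0+}$ corresponds to a homomorphism onto a finite $p$-subgroup $S\subset T^\vee$. Let $W_1$ be the pointwise stabilizer of $S$ in $W$. Since $p\nmid|W|$, the group $S$ lies in the identity component of $(T^\vee)^{W_1}$. So $W_1$ is a parabolic subgroup.

If $W_1\ne W$, induction from the corresponding Levi subgroup is an equivalence onto the block of $\pi$ [Ro]. Then $\pi$ is fully induced, which contradicts square-integrability.

Thus $\chi|_{T_{0+}}$ is $W$-invariant, and it extends to a unitary character of $G(k)$. So $\pi$ is a character twist of a depth-zero representation. This twist changes neither $\nu(\pi)$ nor $\mathrm{WF}(\hat\pi)$, and Theorem 1 applies. ∎

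*Proof of Corollary 3.* The dual $\pi$ of $\Pi_v$ is the unique constituent of its principal series that contains the Steinberg representation of the hyperspecial subgroup. In the Kazhdan–Lusztig classification it is the irreducible standard module for the trivial local system on the open orbit in the $q$-eigenspace of $tq^{h/2}$. This eigenspace contains $e$, so $N_\pi\ge N$.

A nonzero Fourier coefficient for an orbit $O$ gives a nonzero generalized Whittaker model of $\Pi_v$. By [MW], $O$ lies below a member of $\mathrm{WF}(\Pi_v)$. Theorem 1 gives $O\le d(N_\pi)\le d(N)$. ∎

## References

- [Ac] P. Achar, An order-reversing duality map for conjugacy classes in Lusztig's canonical quotient, *Transform. Groups* 8 (2003).
- [AA] P. Achar, A.-M. Aubert, Supports unipotents de faisceaux caractères, *J. Inst. Math. Jussieu* 6 (2007).
- [AM] P. Arote, M. Mishra, Harish-Chandra induction and Jordan decomposition of characters, arXiv preprint.
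- [AC] H. Atobe, D. Ciubotaru, Endoscopic transfer and the wavefront upper bound conjecture, arXiv:2602.22504.
- [BM] D. Barbasch, A. Moy, Local character expansions, *Ann. Sci. ENS* 30 (1997).
- [BC] C. Benson, C. Curtis, On the degrees and rationality of certain characters of finite Chevalley groups, *Trans. AMS* 165 (1972); corrections, 202 (1975).
- [Be] R. Bezrukavnikov, Perverse sheaves on affine flags and nilpotent cone of the Langlands dual group, *Israel J. Math.* 170 (2009).
- [BHK] C. Bushnell, G. Henniart, P. Kutzko, Types and explicit Plancherel formulae for reductive $p$-adic groups, *Clay Math. Proc.* 13 (2011).
- [BK] C. Bushnell, P. Kutzko, Smooth representations of reductive $p$-adic groups: structure theory via types, *Proc. LMS* 77 (1998).
- [Ca] R. Carter, *Finite Groups of Lie Type*, Wiley, 1985.
- [CK] D. Ciubotaru, J.-L. Kim, The wavefront set: bounds for the Langlands parameter, *Math. Ann.* 393 (2025).
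- [CMO1, CMO2] D. Ciubotaru, L. Mason-Brown, E. Okada, Wavefront sets of unipotent representations of reductive $p$-adic groups I, II, arXiv:2112.14354, arXiv:2303.10713.
- [CMO3] The same authors, The wavefront sets of unipotent supercuspidal representations, arXiv:2206.08628.
- [FOS] Y. Feng, E. Opdam, M. Solleveld, On formal degrees of unipotent representations, *J. Inst. Math. Jussieu* 21 (2022).
- [Ge] M. Geck, On the Kazhdan–Lusztig order on cells and families, *Comment. Math. Helv.* 87 (2012).
- [HLLS] A. Hazeltine, B. Liu, C.-H. Lo, F. Shahidi, On the upper bound of wavefront sets of representations of $p$-adic groups, arXiv:2403.11976.
- [JL] D. Jiang, B. Liu, On wave front sets of global Arthur packets of classical groups: upper bound, arXiv:2107.14429.
- [Lo] C.-H. Lo, On the generic case of Jiang's conjecture, arXiv:2610.41765.
- [L1] G. Lusztig, *Characters of Reductive Groups over a Finite Field*, Princeton, 1984.
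- [L2] G. Lusztig, Intersection cohomology complexes on a reductive group, *Invent. Math.* 75 (1984).
- [L3] G. Lusztig, Cells in affine Weyl groups IV, *J. Fac. Sci. Univ. Tokyo* 36 (1989).
- [L4] G. Lusztig, A unipotent support for irreducible representations, *Adv. Math.* 94 (1992).
- [L5] G. Lusztig, Classification of unipotent representations of simple $p$-adic groups I, *IMRN* (1995); II, *Represent. Theory* 6 (2002).
- [Mi] M. Mishra, A pinned local Langlands correspondence for depth-zero supercuspidal representations, arXiv:2605.05201.
- [MW] C. Mœglin, J.-L. Waldspurger, Modèles de Whittaker dégénérés pour des groupes $p$-adiques, *Math. Z.* 196 (1987).
- [Mo] L. Morris, Tamely ramified intertwining algebras, *Invent. Math.* 114 (1993).
- [MP] A. Moy, G. Prasad, Jacquet functors and unrefined minimal K-types, *Comment. Math. Helv.* 71 (1996).
- [Oh] K. Ohara, On parameters of Hecke algebras for $p$-adic groups, arXiv:2505.16040.
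- [Ok] E. Okada, The wavefront set over a maximal unramified field extension, arXiv:2107.10591.
- [Op] E. Opdam, Spectral transfer morphisms for unipotent affine Hecke algebras, *Selecta Math.* 22 (2016).
- [Ro] A. Roche, Parabolic induction and the Bernstein decomposition, *Compositio Math.* 134 (2002).
- [Sol] M. Solleveld, A local Langlands correspondence for unipotent representations, *Amer. J. Math.* 145 (2023).
- [Som] E. Sommers, Lusztig's canonical quotient and generalized duality, *J. Algebra* 243 (2001).
- [Wa] J.-L. Waldspurger, Représentations de réduction unipotente pour $SO(2n+1)$, III, *Algebra Number Theory* 12 (2018).
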